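\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\len}{\operatorname{length}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The core entropy for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend core entropy from polynomials to all postcritically finite rational maps, as the infimum of the topological entropy over invariant continua which span the postcritical set. We prove that it depends continuously on the map, in every degree. For polynomials this was conjectured by W.~Thurston and proved by Tiozzo, Dudko--Schleicher and Gao--Tiozzo. We also consider the growth rate of the diameter of the sphere in the metrics pulled back by the iterates. This rate is defined for every rational map, and we show that it is continuous at each postcritically finite one.
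\end{abstract}

\maketitle

\section{Introduction}

All rational maps of degree $d$ have topological entropy $\log d$ on the Riemann sphere. For a postcritically finite polynomial, W.~Thurston \cite{T+} obtained a finer invariant, the \emph{core entropy}, by restricting the map to its Hubbard tree. His conjecture that this invariant is continuous was proved by Tiozzo \cite{Ti} and Dudko--Schleicher \cite{DS} in degree two, and by Gao--Tiozzo \cite{GT} in every degree.

A general postcritically finite rational map has no Hubbard tree. Its iterates have many invariant graphs, and none of them is preferred. Cui, Gao and Zeng \cite{CGZ} point out that a definition of core entropy is lacking in this setting, and suggest minimizing the entropy over invariant graphs. We adopt a version of their suggestion and prove that Thurston's conjecture holds for all rational maps.

Let $f$ be a postcritically finite rational map of degree $d\ge2$. Let $E$ be a union of superattracting cycles of $f$, possibly empty, and let $K$ be the complement of its basin. The set $E$ plays the role which infinity plays for a polynomial. A \emph{marking} is a finite forward invariant set $P$ which contains the critical values, has at least three points and meets $K$. A \emph{core} is a forward invariant continuum $H\subset K$ which contains $P\cap K$ and separates any two points of $P\setminus K$. We define the \emph{core entropy} as
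\[
h(f,E):=\inf\{\,h_{top}(f|_H)\ :\ H\text{ is a core}\,\}.
\]
We shall see that it does not depend on the marking.

\begin{theorem}\label{T:main}
Let $f_k$ and $f$ be postcritically finite rational maps of degree $d\geq 2$ with $f_k\to f$. Let $E_k$ and $E$ be unions of superattracting cycles of $f_k$ and $f$. Suppose that, for large $k$, a superattracting cycle of $f$ lies in $E$ if and only if its continuation lies in $E_k$. Then
\[
h(f_k,E_k)\to h(f,E).
\]
\end{theorem}

Nothing is required of the remaining cycles of $f_k$. Three cases are of particular interest.
\begin{enumerate}
\item Let $f$ be a polynomial and $E=\{\infty\}$. The Hubbard tree is a core. Each of its points in the Julia set is marked or separates two marked points in $K$, so it belongs to every core. These points carry all the entropy of the tree. Hence $h(f,E)$ is Thurston's core entropy, and we obtain a new proof of \cite[Theorem 1.2]{GT}.
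\item If $E$ consists of all superattracting cycles, then the cores lie in the Julia set. This is the proposal of \cite{CGZ}, with continua in place of finite graphs.
\item If $E=\emptyset$, then every invariant continuum containing $P$ is a core.
\end{enumerate}
In cases (2) and (3), the theorem gives a continuous function on the set of all postcritically finite maps of degree $d$.

In case (3) we can allow arbitrary perturbations. Let $\sigma$ be the spherical metric. For any rational map $g$, set
\[
\operatorname{dg}(g):=\limsup_{n\to\infty}\frac1n\log\diam\big(\Ch,(g^n)^*\sigma\big),
\]
where the diameter is taken in the path metric.

\begin{theorem}\label{T:diam}
If $f$ is postcritically finite, then $\operatorname{dg}(f)=h(f,\emptyset)$, and the upper limit is a limit. Moreover, the function $\operatorname{dg}$ on the space of all rational maps of degree $d$ is continuous at $f$.
\end{theorem}

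For instance, $\operatorname{dg}$ vanishes at postcritically finite polynomials and equals $\frac12\log d$ at Latt\`es maps.

\subsection{History}
For polynomials, core entropy is computed by a linear algorithm on pairs of external angles \cite{T+}. The proofs of continuity in \cite{Ti,GT} turn this algorithm into an infinite graph and study its spectral determinant. Recent work in this direction includes \cite{G2,Ke}. Gao \cite{G1} studied the entropy of Newton maps on their extended Newton graphs and found that it can be discontinuous. Those graphs are not chosen to minimize entropy, so his invariant differs from ours.

Invariant graphs for iterates of rational maps were constructed in \cite{CFP,BM,CGZ}. We borrow from these papers the method of lifting a homotopy repeatedly and passing to the limit. Maps with a spanning invariant graph of zero entropy are studied in \cite{DHS,Pa}. Our growth rates are close in spirit to the combinatorial expansion factor of \cite{BM} and to D.~Thurston's graph energies \cite{Th}.

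The passage from lengths to geodesic currents in Section \ref{S:currents} is an elementary case of a principle developed by Mart\'inez-Granado and D.~Thurston \cite{MT}. On measured foliations, our operator $T$ is the pullback followed by the puncture-forgetting map of Kahn and Park \cite{KP}. They also relate this map to recurrence of Teichm\"uller rays, and Lemma \ref{L:poles} is of the same nature as their results.

\subsection{The techniques}
There are no external angles, and we know of no linear algorithm. We use the lengths of shortest arcs instead.
\begin{enumerate}
\item In each homotopy class of arcs between marked points we minimize the length of the $n$-th image. These minima are the iterates of a concave operator $T$. Its growth rate $\lambda$ satisfies $h(f,E)=\log\lambda$.
\item Upper semicontinuity is proved by copying short paths from $f$ to a nearby map. Each passage near a critical point requires a correction of bounded cost.
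\item For lower semicontinuity we need a length function which $T$ expands at the rate $\lambda$ and whose nonzero values are bounded away from zero. This \emph{gap} absorbs the errors caused by moving the critical values.
\item The main point is that such a length function exists (Theorem \ref{T:gap}). Compactness gives a geodesic current with the right growth, which fails to have a gap only if it contains an irrational lamination. We choose such a lamination of least complexity and follow its Teichm\"uller ray. If the ray degenerates, the limit yields a simpler lamination with the same growth. If it recurs, then $f$ has a Levy cycle, which is impossible, or $f$ is a Latt\`es map.
\end{enumerate}

\medskip\noindent\textbf{Question.} Is $e^{h(f,E)}$ always an algebraic integer, as it is for polynomials? Does the infimum change if one only allows finite graphs invariant under an iterate? We settle neither point here.

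\subsection{Structure of the paper}
Section \ref{S:length} introduces length functions and states the gap theorem, which is proved in Sections \ref{S:currents} and \ref{S:lam}. Section \ref{S:compare} identifies the growth rate with the core entropy. Sections \ref{S:upper} and \ref{S:lower} contain the two perturbation estimates, and Section \ref{S:end} deduces the main theorems.

\section{Growth rates of length functions}\label{S:length}

\subsection{Notation}
Fix $f$, $E$ and a marking $P$. Let $J$ be the Julia set, $S:=\Ch\setminus P$ and $S_n:=f^{-n}(S)$. Lengths and distances are spherical unless stated otherwise. The letters $C,c$ denote positive constants which may change from line to line.

Every Fatou component contains exactly one point with finite orbit. A point whose orbit lands in $E$ is called an \emph{obstacle}. Around each marked point of the Fatou set choose a small round open disk containing no other marked point. Let $D$ be the union of the disks around $P\setminus K$, and $D'$ the union of the others. We choose them so that $f(\ov D)\subset D$ and $f(\ov{D'})\subset D'$. Put
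\[
X:=\Ch\setminus D,\qquad Y:=X\setminus D',\qquad X_n:=f^{-n}(X),\qquad Y_n:=f^{-n}(Y).
\]
Then $X_n$ decreases to $K$ and $Y_n$ decreases to $J$.

We use the following standard consequences of expansion in the orbifold metric \cite[\S19]{Mi}. The Fatou components have locally connected boundaries, and their diameters tend to zero. Moreover, there are $\theta<1$ and $\Delta$ such that:
\begin{itemize}
\item[(S1)] Every lift by $f^n$ of a path in $Y$ of length at most $1$ has diameter at most $C\theta^n$.
\item[(S2)] Let $V$ be a small round disk meeting $Y$, whose closure contains no marked point except possibly its center. Then the components of $f^{-n}(V)$ are Jordan domains mapped with degree at most $\Delta$. Their diameters tend to zero as $n\to\infty$. They also tend to zero with the radius of $V$, uniformly in $n$.
\end{itemize}

A \emph{network} $W$ is a connected finite union of Jordan arcs. Its \emph{cost} $|W|_n$ is the sum of the lengths of the paths obtained by composing these arcs with $f^n$. We set $|W|_n=\infty$ if $f^n(W)$ meets $D$. A \emph{skeleton} is a network which contains $P\cap K$, avoids $P\setminus K$, and separates any two points of $P\setminus K$. Let
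\[
L_n:=\inf\{\,|W|_n\ :\ W\text{ is a skeleton}\,\}.
\]

\subsection{Length functions}
Identify $S$ topologically with the interior of the convex core $\ov S$ of a hyperbolic surface $\Gamma\backslash\mathbb H$. We take one boundary geodesic for each point of $P\cap K$ and one cusp for each point of $P\setminus K$. Let $\BB$ be the set of boundary lines of the universal cover of $\ov S$.

An \emph{arc} is a path, not necessarily simple, with endpoints in $P\cap K$ and interior in $S$. Homotopy classes of arcs correspond to $\Gamma$-orbits in $\BB\times\BB$. A \emph{length function} is a $\Gamma$-invariant pseudometric $\ell$ on $\BB$, which we also regard as a function of arcs. It has a \emph{gap} if its nonzero values are bounded below by a positive constant. A family of arcs \emph{generates} if their lifts form a connected graph on $\BB$.

\begin{lemma}\label{L:gen}
Every skeleton contains a finite generating family of arcs, each of which passes through any point at most twice.
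\end{lemma}

\begin{proof}
A skeleton is a locally connected continuum. Hence it contains a finite connected graph through $P\cap K$ with at most one marked point in each face. Every arc can be pushed into this graph. Choose a spanning tree rooted at a marked point. Take the paths in the tree to the other marked points and the loops determined by the remaining edges, and cut them at the marked points.
\end{proof}

Fix a generating family $e_1,\dots,e_k$ and put $\|\ell\|:=\sum\ell(e_i)$. Let $\ell_0(\alpha)$ be the infimum of the lengths of the arcs in $X$ homotopic to $\alpha$. It is bounded below on nontrivial arcs. By compactness of $X$, an arc of length $L$ in $X$ is homotopic to a chain of at most $C(L+1)$ generators. Therefore every length function satisfies
\begin{equation}\label{E:dom}
\ell\le C\|\ell\|\,\ell_0 .
\end{equation}

\subsection{The growth rate}
Define
\[
T\ell(\alpha):=\inf\{\,\ell(f\circ\alpha')\ :\ \alpha'\text{ is homotopic to }\alpha\text{ and has interior in }S_1\,\}.
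\]
This is again a length function: for the triangle inequality, concatenate two arcs and push the result off their common endpoint. The operator $T$ is monotone, homogeneous and superadditive, and it preserves the property of having a gap. By homotopy lifting, $T^n$ is given by the same formula for $f^n$. In particular, for $\ell_n:=T^n\ell_0$ the number $\ell_n(\alpha)$ is the infimum of $\len(f^n\circ\alpha')$ over the representatives $\alpha'$ in $X_n$.

By \eqref{E:dom} we have $\|\ell_{n+m}\|\le C\|\ell_n\|\|\ell_m\|$. Hence the \emph{growth rate}
\[
\lambda:=\lim_{n\to\infty}\|\ell_n\|^{1/n}
\]
exists, and $\|\ell_n\|\ge c\lambda^n$. Nontrivial arcs have nontrivial images, so $\lambda\ge1$.

\begin{theorem}\label{T:gap}
There are a nonzero length function $\ell$ with a gap, an integer $n_0\geq1$ and $c>0$ such that $T^n\ell\ge c\lambda^n\ell$ for all large multiples $n$ of $n_0$.
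\end{theorem}

The proof occupies the next two sections. We first note a consequence.

\begin{corollary}\label{C:lower}
For all large $n$ we have $L_n\ge c\lambda^n$.
\end{corollary}

\begin{proof}
Let $r$ be the residue of $n$ modulo $n_0$. The function $T^r\ell$ is nonzero and has a gap, and $\ell_n\ge c\lambda^nT^r\ell$ by \eqref{E:dom}. Given a skeleton $W$, one of the arcs $\alpha$ of Lemma \ref{L:gen} has $T^r\ell(\alpha)>0$. Then $2|W|_n\ge\ell_n(\alpha)\ge c\lambda^n$.
\end{proof}

\section{Dominant geodesic currents}\label{S:currents}

\subsection{From lengths to currents}
The limit set of $\Gamma$ is a Cantor set whose complementary intervals correspond to the elements of $\BB$. Thus $\BB$ is cyclically ordered, and distinct $a,b\in\BB$ cut the limit set into two compact open sets $(a,b)$ and $(b,a)$.

A \emph{current} is a $\Gamma$-invariant Radon measure $\mu$ on the set of unoriented geodesics with endpoints in the limit set. It defines a length function: $\mu(a,b)$ is the measure of the geodesics joining $(a,b)$ to $(b,a)$. These are the geodesics which meet the common perpendicular of $a$ and $b$.

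For a closed curve $\gamma$, regarded as an element of $\Gamma$, put $\mu(\gamma):=\lim_k\mu(a,\gamma^ka)/k$. For a closed geodesic this is the intersection number $i(\mu,\gamma)$. By considering arcs which wind $k$ times along $\gamma$, we see that
\begin{equation}\label{E:closed}
T^n\mu\ge\nu\quad\Longrightarrow\quad\mu(f^n\circ\gamma)\ge\nu(\gamma)\ \text{ for all closed curves }\gamma\subset S_n .
\end{equation}
We call a current \emph{dominant} if it is nonzero and $T^n\mu\ge\lambda^n\mu$ for some $n\ge1$.

\begin{lemma}\label{L:exist}
There is a dominant current.
\end{lemma}

\begin{proof}
For $t<1/\lambda$ let $\mu_t:=\sum_{n\ge0}t^n\ell_n$. Then $T\mu_t\ge t^{-1}(\mu_t-\ell_0)$, and $\|\mu_t\|\to\infty$ as $t\uparrow1/\lambda$. By \eqref{E:dom}, a subsequence of $\mu_t/\|\mu_t\|$ converges pointwise to a length function $\mu$ with $\|\mu\|=1$. Passing to the limit on each arc gives $T\mu\ge\lambda\mu$.

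Let $a,b,a',b'\in\BB$ be in cyclic order. In the universal cover, a path from $a$ to $a'$ meets every path from $b$ to $b'$. Exchanging their final parts shows that
\[
\ell_n(a,a')+\ell_n(b,b')\ge\ell_n(a,b')+\ell_n(b,a').
\]
So the same inequality holds for $\mu$. Assign to the box $(a,b)\times(a',b')$ the mass
\[
\tfrac12\big[\mu(a,a')+\mu(b,b')-\mu(a,b')-\mu(b,a')\big]\ge0,
\]
where we allow $b=a'$ and $b'=a$. This assignment is finitely additive. Since the boxes are compact and open, it extends to a Radon measure. The box $(a,b)\times(b,a)$ has mass $\mu(a,b)$, as required.
\end{proof}

\subsection{Decomposition of currents}
By an \emph{irrational lamination} we mean a minimal, compactly supported measured lamination which is not a closed curve.

Burger, Iozzi, Parreau and Pozzetti \cite[Theorems 1.2 and 1.7]{BIPP} prove the following. For every current $\mu$ there is a finite family of disjoint simple closed geodesics, containing $\partial\ov S$ and not crossed by the support of $\mu$, such that on each complementary region $R$ one of three things happens:
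\begin{itemize}
\item the restriction $\mu_R$ is zero;
\item $i(\mu_R,\cdot)$ has a positive lower bound on the closed geodesics in $R$;
\item $\mu_R$ is an irrational lamination which fills $R$.
\end{itemize}
We denote the restrictions of the third kind by $\nu_1,\dots,\nu_r$, and write
\[
\mu=\mu_0+\nu_1+\dots+\nu_r .
\]

\begin{lemma}
The current $\mu_0$ has a gap.
\end{lemma}

\begin{proof}
It is a finite sum of weighted closed geodesics and of restrictions $\mu_R$ of the second kind, so it suffices to treat the latter. If $\mu_R(\alpha)>0$, then the geodesic representative of $\alpha$ crosses $R$ in a segment between two boundary geodesics. Let $u,v\in\pi_1(R)$ be the boundary loops at its ends. For large $k$, the element $u^kv^k$ is represented by a closed geodesic in $R$, and $i(\mu_R,u^kv^k)\le2\mu_R(\alpha)$.
\end{proof}

The next lemma is a converse of \eqref{E:closed}. For a subsurface $R\subset S$, let $\wh R$ be its union with those complementary disks which contain no marked point.

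\begin{lemma}\label{L:ext}
Let $F=f^n$. Let $\EE$ be a family of disjoint simple closed geodesics in $S$ not crossed by a current $\mu$, and let $R^*$ be a component of $S\setminus F^{-1}(\EE)$. Let $\nu$ be a compactly supported measured lamination isotopic into $\wh{R^*}$, with no leaf peripheral in $\wh{R^*}$. If $\mu(F\circ\gamma)\ge\nu(\gamma)$ for all closed curves $\gamma\subset R^*\cap S_n$, then $T^n\mu\ge\nu$.
\end{lemma}

\begin{proof}
Let $\alpha$ be an arc with interior in $S_n$. We may assume that $F\circ\alpha$ is a geodesic perpendicular to $\partial\ov S$. Let $\beta_1,\beta_2,\dots$ be the maximal subpaths of $\alpha$ in $\wh{R^*}$, and let $m_k$ be the $\mu$-measure of the geodesics crossing $F\circ\beta_k$. Then $\sum m_k\le\mu(F\circ\alpha)$.

Each end of $\beta_k$ lies on a boundary curve or at a puncture of $\wh{R^*}$. The loop around it fixes exactly one point of the $\mathbb R$-tree dual to $\nu$, since it is disjoint from $\nu$ and is not a leaf. Let $d_k$ be the distance between the two fixed points. The rest of $\alpha$ misses $\nu$, so $\nu(\alpha)\le\sum d_k$.

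Form a closed curve $\gamma_k$ in $R^*$ as follows. Follow $\beta_k$, going along the boundary of any disk of $\wh{R^*}\setminus R^*$ instead of entering it. Turn around the final end, return the same way, and turn around the initial end. Then $\nu(\gamma_k)=2d_k$. The added parts are mapped along $\EE\cup\partial\ov S$, so $\mu(F\circ\gamma_k)\le2m_k$. Hence $d_k\le m_k$, and $\nu(\alpha)\le\mu(F\circ\alpha)$.
\end{proof}

\begin{lemma}\label{L:dich}
Let $\mu$ be a dominant current. Then either the conclusion of Theorem \ref{T:gap} holds, or one of the irrational components $\nu_i$ of $\mu$ is dominant.
\end{lemma}

\begin{proof}
Suppose $T^n\mu\ge\kappa\mu$ with $\kappa=\lambda^n$, and put $F=f^n$. Let $\EE$ consist of the interior geodesics of the decomposition of $\mu$. By \eqref{E:closed}, every component of $F^{-1}(\EE)$ has zero intersection with $\nu_i$. So $\nu_i$ is isotopic into $\wh{R^*}$ for some component $R^*$ of $S\setminus F^{-1}(\EE)$.

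The set $R^*\cap S_n$ covers one region of the decomposition. On closed curves in that region, $\mu$ agrees with one of $\mu_0,\nu_1,\dots,\nu_r$. We call this current $\mu'$ the \emph{parent} of $\nu_i$. Lemma \ref{L:ext} gives $T^n\mu'\ge\kappa\nu_i$.

If some $\nu_i$ is its own ancestor, it is dominant. Otherwise every $\nu_i$ descends from $\mu_0$ in at most $r$ steps. The length function $\ell:=\sum_{k=0}^rT^{kn}\mu_0$ then has a gap and satisfies $c\mu\le\ell\le CT^{rn}\mu$. For $k\ge r$ we get
\[
T^{kn}\ell\ge c\,T^{kn}\mu\ge c\,\kappa^{k-r}T^{rn}\mu\ge c'\kappa^k\ell .\qedhere
\]
\end{proof}

\section{Dominant laminations and the Teichm\"uller flow}\label{S:lam}

Throughout this section we assume that the conclusion of Theorem \ref{T:gap} fails. By Lemmas \ref{L:exist} and \ref{L:dich}, there is a dominant irrational lamination. We choose one, $\nu$, whose number $s$ of complementary regions in $\Ch$ is least. Let $T^n\nu\ge\kappa\nu$ with $\kappa=\lambda^n$, and put $F=f^n$.

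\subsection{Two flat surfaces}
Let $R\subset S$ be the subsurface filled by $\nu$. Its complementary disks, each of which contains at least two marked points, will be called \emph{holes}. Collapse the holes to points. This gives a sphere $\Sigma$ with $R=\Sigma\setminus Q$, where $Q$ is the image of $P$.

The lamination $\nu$ corresponds to a measured foliation of $\Sigma$ with a set $Z\supset Q$ of $s$ distinguished points, one for each complementary region. The number of prongs at such a point is the number of cusps of its region, and no leaf joins two points of $Z$. All leaves are dense, so this is the vertical foliation of a quadratic differential $q$ for some conformal structure \cite[Chapter II]{HM}. We scale the vertical direction so that $q$ has area one.

Let $\nu^\perp$ be the horizontal lamination of $q$. If $x+iy$ is a flat coordinate for $q$, let $q_t$ have flat coordinate $e^tx+ie^{-t}y$. For a closed curve $\gamma\subset S$ put
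\[
\|\gamma\|_t:=e^t\nu(\gamma)+e^{-t}\nu^\perp(\gamma).
\]

As in the proof of Lemma \ref{L:dich}, $R$ is isotopic into $\wh{R^*}$ for a component $R^*$ of $S\setminus F^{-1}(\partial R)$, and $R^*\cap S_n$ covers $R$. Collapse the complementary disks of $R^*$ to get a sphere $\Sigma^*$, and let $Q^*$ be the image of $P$ in it. Then $\Sigma^*\setminus Q^*$ is identified with $\wh{R^*}$. The map $F$ induces a covering $\Sigma^*\to\Sigma$ branched only over $Q$. Put $q^*:=F^*q$.

For closed curves $\gamma\subset R^*\cap S_n$ and $t\ge0$ we have
\begin{equation}\label{E:key}
\kappa e^t\nu(\gamma)\le\int_{F\circ\gamma}|\re\sqrt{q_t}|,
\qquad
\|\gamma\|_t\le C\int_{F\circ\gamma}|\sqrt{q_t}| .
\end{equation}
The first inequality follows from \eqref{E:closed}. For the second, spread $\nu^\perp$ with bounded density over a neighborhood of a train track in $\Sigma^*$ which avoids $F^{-1}(Z)$. This gives
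\[
\nu^\perp(\gamma)\le C\int_{F\circ\gamma}|\sqrt q|\le Ce^t\int_{F\circ\gamma}|\sqrt{q_t}|,
\]
which we combine with the first inequality.

\subsection{Recurrence}

\begin{proposition}\label{P:rec}
There are times $t_j\to\infty$ such that the surfaces $(\Sigma,q_{t_j},Z)$ converge with no two points of $Z$ colliding.
\end{proposition}

\begin{proof}
\emph{Choice of the times.} The first return of vertical leaves to a horizontal segment of length $1/j$ cuts $\Sigma$ into a bounded number of rectangles. One of them has area at least $c$ and width at most $1/j$. It becomes a square at a time $t_j$, and $t_j\to\infty$.

Pass to a subsequence along which the marked spheres $(\Sigma,Z)$ converge to a stable tree of spheres, by pinching multicurves $\EE_j\subset\Sigma\setminus Z$. The nodes and the points of $Z$ on a component $A$ of the limit are its \emph{special points}. We may assume that on each $A$ the differentials $q_{t_j}$ converge, locally uniformly off the special points, to an integrable differential $q_A$.

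Call $A$ \emph{massive} if $q_A\ne0$. A massive component exists. Indeed, normalize the conformal embeddings of our squares by their $2$-jets at the center. By Koebe compactness, $q_{t_j}$ has a nonzero limit in these coordinates. This limit has at least four poles, so the coordinates belong to a component.

If there is only one component, we are done. Suppose there are several. Then each has fewer than $s$ special points.

\smallskip
\emph{The limit laminations.} Let $A$ be massive, and let $Q_A\subset A$ be the set of limits of points of $Q$. It contains all poles of $q_A$. For large $j$, deleting small disks around $Q_A$ defines a subsurface $A_j\subset R$ homeomorphic to $A\setminus Q_A$. The vertical foliation of $q_A$ thus gives a measured lamination $\nu_{A,j}$ in $A_j$, without peripheral leaves. Fix finitely many simple closed curves $w$ filling $A\setminus Q_A$, and denote their copies in $A_j$ by $w_j$. Uniformly over closed curves $\gamma\subset S$,
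\begin{equation}\label{E:limit}
i(w_j,\gamma)\le C\|\gamma\|_{t_j},
\qquad
\nu_{A,j}(\gamma)\le e^{t_j}\nu(\gamma)+o(1)\|\gamma\|_{t_j}.
\end{equation}

To see this, pull the image of $\gamma$ in $\Sigma$ tight in the metric $q_{t_j}$, allowing it to touch $Q$. Its horizontal and vertical variations become $e^{t_j}\nu(\gamma)$ and $e^{-t_j}\nu^\perp(\gamma)$, so its length is at most $\|\gamma\|_{t_j}$. Each $w_j$ has an annular neighborhood of definite width, and this gives the first inequality.

For the second, note that outside the disks of $q_A$-radius $\eta$ about the special points we have
\[
|\re\sqrt{q_A}|\le|\re\sqrt{q_{t_j}}|+o(1)|\sqrt{q_{t_j}}|.
\]
A visit to one of these disks can be rerouted through its center at a cost $2\eta$. We count several visits as one if the curve stays in a disk of fixed radius between them. There are then $O(\|\gamma\|_{t_j})$ visits. Now let $j\to\infty$ and then $\eta\to0$.

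\smallskip
\emph{The limit laminations are expanded.} The curves of $\EE_j$ have representatives whose $q_{t_j}$-lengths tend to zero. By \eqref{E:key} and \eqref{E:limit}, their preimages in $R^*$ have zero intersection with all the $w_j$ for large $j$. So $A_j$ is isotopic into $\wh{B_j}$ for a component $B_j$ of $R^*\setminus F^{-1}(\EE_j)$.

Off $F^{-1}(Z)$, the surface $B_j$ is a covering of bounded degree of some component $A'$ minus its special points. Pass to a subsequence on which the following are constant: the component $A'$, the covering, and the set of ends of the covering which lead to marked points. Then all the surfaces $\wh{B_j}$ are identified with one surface $B$.

A fixed closed curve in the covering gives curves $\gamma_j\subset B_j$, and $\|\gamma_j\|_{t_j}$ is bounded by \eqref{E:key}. Apply this to a finite family filling $B$. By \eqref{E:limit}, the curves $w_j$ have bounded intersection with this family, so they lie in finitely many isotopy classes of $B$. As they fill $A_j$, so do the embeddings $A\setminus Q_A\to B$. After passing to another subsequence, $\nu_{A,j}$ is a fixed lamination of $B$.

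Thus $\nu_{A,j}(\gamma_j)$ is independent of $j$. Letting $j\to\infty$ in \eqref{E:key} and \eqref{E:limit} gives
\[
\kappa\,\nu_{A,j}(\gamma_j)\le\int_{F\circ\gamma_j}|\re\sqrt{q_{A'}}|,
\]
where $F\circ\gamma_j$ is viewed as a fixed curve in $A'$. In particular $A'$ is massive. Homotopies in $A'\setminus Q_{A'}$ lift, so we may replace the right side by $\nu_{A',j}(F\circ\gamma_j)$. Lemma \ref{L:ext}, applied to the boundary of $A'_j$, now yields
\[
T^n\nu_{A',j}\ge\kappa\,\nu_{A,j}
\]
for all large $j$ in the subsequence.

\smallskip
\emph{Conclusion.} We do this for all massive components and fix one large $j$. The map $A\mapsto A'$ has a cycle, so some $\nu_{A,j}$ is dominant. By Lemma \ref{L:dich}, it has a dominant irrational component. Each complementary region of that component contains a point of $Q_A$ or a zero of $q_A$, hence a special point of $A$. So it has fewer than $s$ complementary regions, contrary to the choice of $\nu$.
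\end{proof}

\subsection{The poles of the pullback}

\begin{lemma}\label{L:poles}
Every pole of $q^*$ belongs to $Q^*$.
\end{lemma}

\begin{proof}
The vertical foliation of $q^*$ has no saddle connections, so it is minimal. By Proposition \ref{P:rec}, a subsequence of $F^*q_{t_j}$ converges in its stratum. Masur's criterion \cite{Ma} says that a minimal foliation whose Teichm\"uller ray does not diverge in moduli space is uniquely ergodic. Hence the vertical foliation of $q^*$ is ergodic.

On the universal cover of $\Sigma^*\setminus Q^*$, let $\rho(z,z')$ be the infimum of $\int|\re\sqrt{q^*}|$ over all paths from $z$ to $z'$. This pseudometric vanishes along vertical leaves. It is not identically zero, by \eqref{E:key}.

Horizontal segments are Lipschitz curves for $\rho$. By Kirchheim's metric differentiation theorem \cite{Ki}, for almost every $z$ there is $a(z)\geq0$ such that
\[
\rho(z+u,z+v)=a(z)|u-v|+o(|u|+|v|)\qquad(u,v\in\mathbb R).
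\]
The function $a$ descends to $\Sigma^*$ and is constant along vertical leaves. So it is almost everywhere equal to a constant, which is positive because $\rho\not\equiv0$.

Suppose that $q^*$ has a pole outside $Q^*$. For the metrics $F^*q_{t_j}$, a ball of fixed radius $r$ about this pole is a flat cone $\{|\zeta|<r\}/\pm$ disjoint from $Q^*$. For $0<y<r/2$, the points $\pm r/2+iy$ lie on one vertical leaf inside the cone. So their $\rho$-distance is zero.

The points $x+iy$ with $|x|<r/4$ and $0<y<r/2$ form a set of area $r^2/4$. Hence the points which lie in infinitely many of these sets have positive area. At such a point $z$ there are arbitrarily small $u<0<v$ with $\rho(z+u,z+v)=0$. This forces $a(z)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gap}]
By Lemma \ref{L:poles}, the vertical foliation of $q^*$ defines a minimal filling lamination $\nu^*$ on $\Sigma^*\setminus Q^*$. By \eqref{E:key}, $\nu^*\ge\kappa\nu$ on closed curves. Continuity of the intersection number gives $\kappa\,i(\nu,\nu^*)\le i(\nu^*,\nu^*)=0$. So $\nu$ and $\nu^*$ have the same support.

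Thus $\wh{R^*}$ is isotopic to $R$, and $Q^*$ is identified with $Q$ in a way which preserves the number $k(z)$ of prongs. The induced map $F:Q\to Q$ satisfies
\[
k(z)=\deg_z(F)\cdot k(F(z)).
\]
In particular, its local degree is one along every cycle.

A point of $\Sigma^*$ lying over a puncture of $R$ comes from a single point of $\Ch$. So holes are mapped to holes. If there is a hole, we obtain a Levy cycle: a cycle of non-peripheral curves in $S$, each isotopic to a degree one preimage of the next. This is impossible, since $F:S_n\to S$ is a local isometry and the inclusion $S_n\to S$ is a strict contraction for the Poincar\'e metrics.

So there are no holes, and $\Sigma^*\to\Sigma$ is the map $F$ on the whole sphere. The differentials $q$ and $q^*$ have the same $m$ poles, and the zeros of each have total order $m-4$. Counting the zeros of $F^*q$ gives $m-4\ge\deg(F)(m-4)$. Hence $m=4$, and neither differential has zeros. This means that $F$ is a self-covering of a $(2,2,2,2)$ orbifold, that is, a Latt\`es map.

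Then $E=\emptyset$, and $F$ multiplies the flat orbifold metric by $\sqrt{\deg F}$. The length function $\ell$ of this metric is comparable to $\ell_0$, so it has a gap. It satisfies $T^n\ell=\sqrt{\deg F}\,\ell$, and so $\sqrt{\deg F}=\lambda^n$. Thus the conclusion of the theorem holds, contrary to our assumption.
\end{proof}

\section{The comparison of growth rate and core entropy}\label{S:compare}

\subsection{Refining paths}
Let $G\subset Y\cap S$ be a connected graph made of \emph{circles} and of pairwise disjoint \emph{edges} with endpoints on the circles. The circles are the components of $\partial D'$ together with a small circle around each point of $P\cap J$. We require that each face of $G$ contain at most one marked point. The preimages of circles and edges will be called the circles and edges of $f^{-k}(G)$.

For every $k\ge1$ there is a map
\[
\phi:G\to f^{-k}(G),
\]
homotopic in $Y\cap S$ to the inclusion, with the following properties. It sends vertices to vertices, each circle to the circle around the same marked point, and each edge to a path through at most $C\|\ell_k\|$ edges. To construct it, regard an edge as an arc, and choose a representative which nearly realizes $\ell_k$. Push its $k$-th image into $G$ and lift the result. The homotopy can be chosen with tracks of bounded length, moving $\partial D'$ within $f^{-k}(\ov{D'})$.

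We say that a path $\gamma\subset S_n$ has \emph{size at most $m$ at level $n$} if $f^n\circ\gamma$ is a concatenation of at most $m$ piecewise smooth pieces, each of which either lies in $\ov{D'}$, or lies in $Y$ and has length at most one. Put $K^\circ:=K\setminus\bigcup_nf^{-n}(P)$.

\begin{lemma}\label{L:refine}
Let $\lambda'>\lambda$. Let $\gamma$ have endpoints in $K^\circ$ and size at most $m$ at level $j$, and let $n\ge j$. Then $\gamma$ is homotopic in $S_j$, with fixed endpoints and within its $C\theta^j$-neighborhood, to a path of size at most $Cm\lambda'^{\,n-j}$ at level $n$. The constant $C$ does not depend on $\gamma,m,j,n$.
\end{lemma}

\begin{proof}
We first pass from level $0$ to level $k$. Leave the pieces in $\ov{D'}$ where they are. Push each maximal run of the other pieces into $G$, using at most $Cm$ edges in total. Then move it by the homotopy to $\phi(G)$, inserting the tracks of its two ends.

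A track which starts on $\partial D'$ counts as one piece at level $k$. So does a passage along a circle in the Fatou set. A passage along a circle around a Julia point can be shrunk towards that point, and then counts as boundedly many pieces. The paths inserted at the two endpoints of $\gamma$ have bounded length. They can be pushed into $X_k\cap S_k$ with bounded size.

The new size is therefore at most $C\|\ell_k\|m+C_k$, where $C$ is independent of $k$. Every point which moves does so along a path in $Y$ of length at most $C_k$.

Fix $k$ with $C\|\ell_k\|\le\lambda'^{\,k}$. Apply this step to $f^j\circ\gamma$ and lift it. Repeat at levels $j+k,j+2k,\dots$, and finish with one step of length less than $k$. The bound on the size follows by induction. By (S1), the total displacement is at most $C\sum_i\theta^{j+ik}$.
\end{proof}

\subsection{The entropy of cores}

\begin{proposition}\label{P:var}
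For the marking $P$ we have
\[
h(f,E)=\log\lambda=\lim_{n\to\infty}\frac1n\log L_n .
\]
\end{proposition}

\begin{proof}
By Corollary \ref{C:lower}, it suffices to prove the following two statements.

\smallskip
\emph{For every $\lambda'>\lambda$ there is a core of entropy at most $\log\lambda'$.} Choose $k$ so that $\phi$ sends each edge through at most $\lambda'^{\,k}$ edges. We parametrize $\phi$ so that $\psi:=f^k\circ\phi:G\to G$ is a piecewise monotone Markov map.

Lifting the homotopy repeatedly gives maps $\phi_i:G\to f^{-ik}(G)$, homotopic to the inclusion, with $f^k\circ\phi_{i+1}=\phi_i\circ\psi$. By (S1), they converge uniformly to a map $\pi:G\to J$ with $f^k\circ\pi=\pi\circ\psi$. Let $\Lambda$ be the set of points whose $\psi$-orbit stays in the closed edges of $G$. Then
\[
H_0:=\bigcup_{0\le j<k}f^j(\pi(\Lambda))
\]
is compact and forward invariant, and has entropy at most $\log\lambda'$.

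Add to $H_0$ all closed internal rays which land in $H_0$ and belong to Fatou components contained in $K$. The resulting set $H_1$ is compact and forward invariant. It has the same entropy as $H_0$, because the added points converge to attracting cycles.

The edges of $\phi_i(G)$ lie within $C\theta^{ik}$ of $H_0$. Replace each passage of $\phi_i(G)$ along a circle by two radial segments to the point of $f^{-ik}(P)$ inside that circle, using internal rays in the Fatou set. This does not change winding numbers about the points of $P\setminus K$. So we get skeletons, and any Hausdorff limit of them is a continuum in $H_1$ which contains $P\cap K$ and separates the points of $P\setminus K$. The component of $H_1$ containing this continuum is forward invariant, so it is a core.

\smallskip
\emph{Every core $H$ satisfies $\limsup\frac1n\log L_n\le h_{top}(f|_H)$.} Fix a large integer $N$. No critical point in $J$ is periodic, and the other critical points are mapped into $D\cup D'$. So there is $r>0$ such that the orbit of any point of $Y_n$ comes $r$-close to a critical point at most $(2d-2)(n/N+1)$ times before time $n$.

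Choose $\eta$ so that $f$ is injective on each $2\eta$-ball whose center is not $r$-close to a critical point. Cover $K\cap Y$ by finitely many disks $V\subset X$ as in (S2), all of whose pullbacks have diameter less than $\eta$. Choose $\eta'<\eta$ so that each $\eta'$-ball centered in $K\cap Y$ lies in one of these disks.

Let $x\in H\cap Y_n$, and choose $V\supset B(f^n(x),\eta')$. Pull $V$ back along the orbit of $x$, keeping at time $j$ only the components which meet $B(f^j(x),\eta')$. Their number can increase only when $f^j(x)$ is $r$-close to a critical point, and then by a factor at most $d$. Thus the points which $\eta'$-shadow $x$ up to time $n$ are covered by at most $d^{(2d-2)(n/N+1)}$ components of $f^{-n}(V)$. Given $\epsilon>0$, it follows for large $N$ that $H\cap Y_n$ is covered by at most $Ce^{n(h_{top}(f|_H)+\epsilon)}$ such components.

The rest of $H$ lies in $f^{-n}(D')$. A component of $f^{-n}(D')$ which meets $H$ has a boundary point in $H\cap Y_n$. By (S2), each of the previous components meets only boundedly many components of $f^{-n}(D')$. So $H$ is covered by a family of Jordan domains in $X_n$ whose cardinality satisfies the same bound.

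Each of these domains has a point from which every other point of it is reached by a lifted segment of bounded cost. Two points of $P\cap K$ are joined by a chain of overlapping domains without repetition. Two points of $P\setminus K$ are separated by a loop following a closed chain, and a shortest such chain has no repetition. The union of these paths and loops is a skeleton. Hence $L_n\le Ce^{n(h_{top}(f|_H)+\epsilon)}$.
\end{proof}

\section{The upper bound for nearby maps}\label{S:upper}

A \emph{perturbation} of $(f,E)$ is a pair $(g,E_g)$, with $g$ a rational map of degree $d$ close to $f$, of one of two kinds.
\begin{itemize}
\item The map $g$ is postcritically finite, and $E_g$ is related to $E$ as in Theorem \ref{T:main}.
\item We have $E=E_g=\emptyset$, and $g$ is arbitrary.
\end{itemize}
Let $K_g$ be the complement of the basin of $E_g$. Attracting basins and repelling cycles persist. So $K_g\to K$ in the Hausdorff metric as $g\to f$, and for $g$ near $f$ we have $D\cap K_g=\emptyset$ and $D'\subset K_g$. Every critical value of an iterate of $g$ lies in $K_g$ or is an obstacle of $g$.

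In this section costs are computed for $g$. For the first kind we take any marking of $g$, and we take the corresponding set $D_g$ as small as needed. For the second kind $D_g=\emptyset$.

\begin{proposition}\label{P:upper}
Let $\lambda''>\lambda$. For every perturbation close enough to $f$ there is $C_g$ such that any two points of $K_g$ lie in a network $W$ with $|W|_n\le C_g\lambda''^{\,n}$, for each $n$. If $g$ is postcritically finite, it also has skeletons satisfying this bound.
\end{proposition}

\begin{proof}
Fix $\lambda'$ with $\lambda<\lambda'<\lambda''$. The \emph{generation} of an obstacle, of $f$ or of $g$, is the first time at which its orbit enters $D$. For $g$ it may be infinite.

\smallskip
\emph{Step 1: model paths for $f$.} For $z\in J$ choose a disk $V\subset Y$ centered at $z$ as in (S2). There is $r>0$ such that:
\begin{itemize}
\item[(M1)] For all large $n$, any two points of $K^\circ\cap B(z,6r)$ are joined by a path of size at most $C\lambda'^{\,n}$ at level $n$, inside the disk concentric with $V$ of half its radius.
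\end{itemize}
Indeed, fix a large $j$, take $r$ so small that these points are joined by short paths of size one at level $j$, and apply Lemma \ref{L:refine}. We also have:
\begin{itemize}
\item[(M2)] If $v$ is an obstacle of $f$ of generation $j\le n$, there is a loop of size at most $C\lambda'^{\,n}$ at level $n$ which is homotopic in $S_j\cap B(v,C_1\theta^j)$ to a small circle around $v$.
\end{itemize}
Indeed, the component of $f^{-j}(D)$ containing $v$ has diameter $O(\theta^j)$. It is mapped with degree at most $d$, because critical values are marked. Join its boundary to $K^\circ$ by the lift of a path of bounded length, and apply Lemma \ref{L:refine}.

Choose a disk $U\subset B(z,r)$ centered at $z$ such that $C_1\theta^j<r$ whenever $\ov U$ contains an obstacle of $f$ of generation $j$. Finitely many such disks $U_i$ cover $J$. We denote their data by $z_i,r_i,V_i$, and put $r_0:=\min r_i$.

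Choose $\delta$ so that each $10\delta$-ball centered in $J$ lies in some $U_i$. Choose $m$ so that $Y_m$ lies within $\delta$ of $J$ and the lifts by $f^m$ in (S1) have diameter less than $\delta$. Finally let $N>m$ be large. From now on, constants named $C$ do not depend on $N$ or $g$, while the closeness of $g$ to $f$ may depend on $N$.

Let $N'\in\{N-m,N\}$. For $g$ near $f$, the components of $g^{-N'}(V_i)$ are disks of diameter less than $r_0$, mapped with degree at most $\Delta$. All critical values of $g^{N'}$ in $V_i$ lie in $U_i$. The obstacles of $g$ of generation at most $N$ correspond bijectively to those of $f$ and are close to them, since a Fatou component contains at most one obstacle.

\smallskip
\emph{Step 2: the local cost.} All networks below are required to avoid the obstacles of $g$. Let $M_n$ be the infimum of the numbers $M\geq1$ with the following property. For all $k\le n$, all $i$ and all $x\in K_g\cap U_i$, there are networks $W\subset V_i$ through $x$ with $|W|_k\le M$ which perform either of these tasks:
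\begin{itemize}
\item[(a)] contain a given point $y\in K_g\cap U_i$;
\item[(b)] separate a given obstacle $v\in U_i$ from a given point $w\ne v$, which is an obstacle or lies outside $V_i$.
\end{itemize}
If $D_g$ is small, then $M_N<\infty$. For $k\le N$ we can use segments and small circles, going around the components of $g^{-k}(D_g)$. We shall prove that
\begin{equation}\label{E:rec}
M_n\le C\lambda'^{\,N}M_{n-N+m}+C_g\qquad(n>N).
\end{equation}

\smallskip
\emph{Step 3: lifting.} Let $\wt V$ be a component of $g^{-N'}(V_i)$, and let $x,y\in K_g\cap\wt V$ have images in $U_i$. We claim that $\wt V$ contains a network $\wt W$ through $x$ and $y$ with $|\wt W|_n\le CM_{n-N'}$. Moreover, if $v\in\wt V$ is an obstacle with image in $U_i$, we can make $\wt W$ separate $v$ from a given obstacle $w\ne v$ and from the complement of $\wt V$.

Consider the critical values of $g^{N'}|_{\wt V}$, the images of $y$ and $v$, and the image of $w$ if $w\in\wt V$. Use (a) to join $g^{N'}(x)$ to those of these points which lie in $K_g$. Use (b) to separate each obstacle in $U_i$ among them from the other obstacles among them and from the complement of $V_i$. The union $W$ of these boundedly many networks is connected.

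Let $\wt W$ be the preimage of $W$ in $\wt V$. Each inner face of $W$ contains at most one critical value, so its preimages are disks. The outer face meets $V_i$ in an annulus without critical values, whose preimage is one annulus along $\partial\wt V$. Hence $\wt W$ is connected, and $|\wt W|_n\le\Delta|W|_{n-N'}$.

The required separation is clear unless $w\in\wt V$ has the same image as $v$. In that case the face containing this image has no other critical value. So each of its preimages contains at most one of $v$ and $w$.

\smallskip
\emph{Step 4: following a model path.} Take a path or loop $\gamma$ from (M1) or (M2) at level $N+m$. It has at most $C\lambda'^{\,N}$ pieces. The image of a piece under $f^N$ either lies in $f^{-m}(\ov{D'})$, or lies in $Y_m$ and has diameter less than $\delta$.

For $g$ near $f$, a piece of the first type lies in a compact part of an attracting basin inside $K_g$. Its cost is bounded independently of $n$, and we keep it.

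For a piece of the second type, the image under $g^N$ lies in a $3\delta$-ball centered in $J$. If one of its endpoints is not in $K_g$, we extend the piece to a point of $K_g$ by lifting a segment of length at most $4\delta$. Adjacent pieces use the same extension. The extended piece lies in a component of some $g^{-N}(U_i)$, and we replace it by a network from Step 3.

The result is a network $W$ which meets $K_g$, lies within $r_0$ of $\gamma$, and satisfies
\begin{equation}\label{E:follow}
|W|_n\le C\lambda'^{\,N}M_{n-N}+C_g .
\end{equation}
Each replacement takes place in a disk containing no obstacle of generation at most $N$. So if $\gamma$ is a loop, $W$ contains a loop with the same winding numbers about these obstacles.

Only finitely many model paths are needed. In (M2) we take the generations at most $N$. In (M1) we take the endpoints from a fine finite net, and we add very short segments to reach the given points of $K_g$. Thus any two points of $K_g\cap B(z_i,5r_i)$ are joined in $V_i$ with the cost \eqref{E:follow}. In particular, this performs task (a).

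\smallskip
\emph{Step 5: separation.} Let $v,w$ be as in (b). Put $u:=w$ if $w$ is an obstacle in $B(z_i,3r_i)$ of larger generation than $v$, and $u:=v$ otherwise.

If $u$ has generation greater than $N$, then $g^{N-m}(u)\in g^{-m}(Y)$, so this point lies in one of the disks $U_l$. Step 3 with $N'=N-m$ gives a network of diameter less than $r_0$ which separates $v$ from $w$.

If $u$ has generation at most $N$, apply Step 4 to the loop (M2) of the corresponding obstacle of $f$. The other one of $v,w$ either has generation at most that of $u$ or lies outside $B(z_i,3r_i)$. In both cases the network separates $v$ from $w$.

In either situation the network lies in $B(z_i,5r_i)$ and meets $K_g$, so Step 4 joins it to $x$. This proves \eqref{E:rec}. For $N$ large enough, it follows that $M_n\le C_g\lambda''^{\,n}$.

\smallskip
The set $K_g$ is connected. It is covered by the $U_i$ and by finitely many disks compactly contained in attracting basins inside $K_g$. A chain of these sets joins any two points of $K_g$ with cost at most $C_g\lambda''^{\,n}$. Any two marked obstacles are separated, with the same bound, by the construction of Step 5 applied to the one of larger generation. Joining these finitely many networks to the marked points of $K_g$ gives a skeleton.
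\end{proof}

\section{The lower bound for nearby maps}\label{S:lower}

Let $D^+\supset\ov D$ be a union of slightly larger disks with the same properties as $D$. In this section the cost $|W|_n$ is computed with $g$ and $D^+$.

\begin{proposition}\label{P:lower}
Let $1<\lambda'<\lambda$. There are $N\geq1$ and $\delta,c>0$ such that the following holds for every rational map $g$ close enough to $f$. If a network $W$ comes within $\delta$ of each point of $P\cap K$ and separates any two points of $P\setminus K$, then $|W|_{kN}\ge c\lambda'^{\,kN}$ for all $k\ge1$.
\end{proposition}

\begin{proof}
Take $\ell$ from Theorem \ref{T:gap}, scaled so that its nonzero values are at least one. Choose $N$ with $T^N\ell\ge2M\ell$, where $M:=\lambda'^{\,N}$.

\smallskip
\emph{Extending $\ell$ to paths.} Let $B\subset X$ be a union of small disjoint disks centered at the points of $P\cap K$. For $x\in X\cap S$ choose a path $\tau_x$ in $X\cap S$, of bounded length, from $x$ to a point of $P\cap K$. If $x\in B$, we take the radius. For a path $\gamma\subset X\cap S$ from $x$ to $y$, put
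\[
\la\gamma\ra:=\ell(\tau_x^{-1}\gamma\tau_y).
\]
This quantity is subadditive, vanishes on paths in $B$, and is either zero or at least one. By \eqref{E:dom}, it is at most $C(1+\len\gamma)$.

Let $B^\circ$ be a union of smaller concentric disks, containing no other point of $f^{-N}(P)$, such that $B^\circ$ and $f^N(B^\circ)$ are compactly contained in $B$. Let $\chi$ be the indicator function of $\Ch\setminus B^\circ$. Every path $\gamma\subset X_N\cap S_N$ from $x$ to $y$ satisfies
\begin{equation}\label{E:path}
\la f^N\circ\gamma\ra\ge2M\la\gamma\ra-C\chi(x)-C\chi(y).
\end{equation}
Indeed, extend $\gamma$ to an arc by two paths of bounded length in $X_N\cap S_N$, using radii at endpoints in $B^\circ$. Apply $T^N\ell\ge2M\ell$ to this arc. Replacing the two extensions and their images by the paths $\tau$ causes a bounded error at each endpoint, and no error at an endpoint in $B^\circ$.

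\smallskip
\emph{Cutting the image.} Let $B_\delta$ be the $\delta$-neighborhood of $P\cap K$. Suppose that $g^N$ is uniformly close to $f^N$, in terms of $\delta$. Let $\gamma\subset S$ be a path from $x$ to $y$ such that $g^N\circ\gamma$ avoids $D^+$.

Delete from $g^N\circ\gamma$ finitely many subpaths lying in $B_\delta$, so that the remaining pieces $\gamma_i$ avoid $B_{\delta/2}$. Each $\gamma_i$ is homotopic in $X\cap S$, along short segments, to the corresponding part of $f^N\circ\gamma$. The other parts of $f^N\circ\gamma$ lie in $B$, and we may perturb them off $P$. Moving an endpoint within $B$ does not change $\la\cdot\ra$. So \eqref{E:path} and subadditivity give
\begin{equation}\label{E:cut}
\sum_i\la\gamma_i\ra\ge2M\la\gamma\ra-C_0\chi(x)-C_0\chi(y),
\end{equation}
where $C_0$ is independent of $\delta$ and $g$. We discard the pieces with $\la\gamma_i\ra=0$.

\smallskip
\emph{Absorbing the errors.} Define
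\[
\xi(x):=C_0\sum_{k\ge0}M^{-k-1}\chi(g^{kN}(x)),
\qquad
\Phi(\gamma):=\la\gamma\ra-\xi(x)-\xi(y).
\]
Then $M\xi(x)=C_0\chi(x)+\xi(g^N(x))$. If $C_0$ is taken large enough, then $\Phi(\gamma)\le C\len\gamma$ for all paths. This is clear for paths of definite length. A short path with an endpoint in $B^\circ$ lies in $B$, and any other short path has $\la\gamma\ra\le C_0/M\le\xi(x)$.

Now choose $\delta$ so small, and $g$ so close to $f$, that the points of $B_\delta$ stay in $B^\circ$ for many iterates of $g^N$. We can thus arrange that $\xi\le1/4$ on $B_\delta$.

All endpoints of the $\gamma_i$ lie in $B_\delta$, except possibly the two endpoints of $g^N\circ\gamma$. By the gap, $\la\gamma_i\ra\ge1$. So \eqref{E:cut} gives
\[
\sum_i\Phi(\gamma_i)\ \ge\ \frac12\sum_i\la\gamma_i\ra-\xi(g^N(x))-\xi(g^N(y))\ \ge\ M\,\Phi(\gamma).
\]
Applying this to each piece in turn, we conclude that
\begin{equation}\label{E:grow}
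\len(g^{kN}\circ\gamma)\ge cM^k\,\Phi(\gamma)
\end{equation}
whenever $g^{kN}\circ\gamma$ avoids $D^+$.

Finally, let $W$ be as in the statement, with finite cost. Adding shortest segments from $W$ to the points of $P\cap K$ gives a skeleton for $f$. By Lemma \ref{L:gen}, it contains an arc on which $\ell\ge1$ and which passes through each point at most twice. Trimming the ends of this arc leaves a path $\gamma\subset W\cap S$ with endpoints in $B_\delta$ and $\la\gamma\ra\ge1$. Then $\Phi(\gamma)\ge1/2$, and \eqref{E:grow} completes the proof.
\end{proof}

\section{The continuity of core entropy of rational maps}\label{S:end}

We first note that $h(f,E)$ does not depend on the marking. Apply Proposition \ref{P:upper} to $g=f$, equipped with a second marking. By Proposition \ref{P:var}, the value of $h$ for the second marking is at most its value for the first. By symmetry they are equal.

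\begin{proof}[Proof of Theorem \ref{T:main}]
For large $k$, the pair $(f_k,E_k)$ is a perturbation of $(f,E)$. Propositions \ref{P:var} and \ref{P:upper} give
\[
\limsup_{k\to\infty}h(f_k,E_k)\le\log\lambda=h(f,E).
\]
This suffices if $\lambda=1$. Otherwise let $1<\lambda'<\lambda$, and take $\delta$ from Proposition \ref{P:lower}.

For $g=f_k$ with $k$ large, choose a marking which contains the obstacles of $g$ in $D^+$, and a preperiodic point of $K_g$ within $\delta$ of each point of $P\cap K$. Let $D_g$ consist of $D^+$ and small disks around the other marked obstacles. Every skeleton for $g$ of finite cost then satisfies the hypotheses of Proposition \ref{P:lower}. By Proposition \ref{P:var}, applied to $g$, we get $h(f_k,E_k)\ge\log\lambda'$. Letting $\lambda'\to\lambda$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:diam}]
Take $E=\emptyset$. Given $\lambda''>\lambda$, Proposition \ref{P:upper} shows that $\operatorname{dg}(g)\le\log\lambda''$ for all $g$ near $f$, including $f$ itself.

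Conversely, join one point of $P$ to the others by shortest paths for the metric $(g^n)^*\sigma$. This gives a network $W\supset P$ with
\[
|W|_n\le\#P\cdot\diam\big(\Ch,(g^n)^*\sigma\big).
\]
For $g=f$, Corollary \ref{C:lower} shows that the diameter is at least $c\lambda^n$ for all large $n$. So the limit exists and equals $\log\lambda=h(f,\emptyset)$. For $1<\lambda'<\lambda$ and $g$ near $f$, Proposition \ref{P:lower} gives $\operatorname{dg}(g)\ge\log\lambda'$. Since $\operatorname{dg}\ge0$ always, $\operatorname{dg}$ is continuous at $f$.
\end{proof}

\end{document}
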